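# Frobenius stability and operator instability of lattices beyond cohomological vanishing

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bader, Lubotzky, Sauer and Weinberger proved that an irreducible lattice is Frobenius stable when all simple factors of the ambient group have rank at least 3, assuming the congruence subgroup property in the Hermitian case. We remove that assumption. We also prove Frobenius stability for all lattices in $\mathrm{Sp}(n,1)$ and $\mathrm{SU}(n,2)$, $n\ge3$, and for all cocompact irreducible lattices in linear products with at least one Kazhdan factor. Finally, we show that no irreducible higher-rank lattice is stable in the operator norm.

## 1. Introduction

Throughout, $G$ is a connected semisimple real Lie group with finite centre and no compact factors, $X=G/K$ is its symmetric space, and $\mathfrak g=\mathfrak k\oplus\mathfrak p$. A lattice $\Gamma<G$ is *irreducible* if $\Gamma N$ is dense for every noncompact closed normal subgroup $N$.

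Write $|A|=(\operatorname{tr}A^*A)^{1/2}$. Let $\Gamma=\langle S\mid R\rangle$ be finitely presented. The *defect* of a homomorphism $\rho:F_S\to U(d)$ is $\max_{r\in R}|\rho(r)-1|$. The group is *Frobenius stable* if, as the defect tends to 0, so does the distance on $S$ from $\rho$ to $\operatorname{Hom}(\Gamma,U(d))$, uniformly in $d$. It is *linearly* Frobenius stable if this distance is at most $C\varepsilon$ whenever the defect is $\varepsilon\le\varepsilon_0$, with $C$ and $\varepsilon_0>0$ independent of $d$. *Operator stability* is defined using the operator norm.

### Previous results

De Chiffre, Glebsky, Lubotzky and Thom [DGLT] proved that $\Gamma$ is Frobenius stable if $H^2(\Gamma,V)=0$ for every unitary representation $V$. Bader and Sauer [BS1] proved that irreducible lattices have property $(T_2)$ when all simple factors have rank at least 3. This means that $H^1(\Gamma,V)=H^2(\Gamma,V)=0$ whenever $V^\Gamma=0$.

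Bader, Lubotzky, Sauer and Weinberger [BLSW, Theorem 1.3] deduced that these lattices are Frobenius stable, except possibly when some factor is Hermitian and the congruence subgroup property fails. They conjectured that there are no exceptions, and more generally that all irreducible higher-rank lattices are Frobenius stable. Vanishing is also known for some lattices of smaller rank, such as those in $F_{4(-20)}$; see [BS2]. To my knowledge, all earlier Frobenius stability results for irreducible lattices that are not virtually free depend on $(T_2)$.

Dadarlat [Da] proved that a linear group with nonzero rational cohomology in a positive even degree is not operator stable. Using this, [BLSW, Theorem 1.5] proves instability for cocompact lattices, except in $\mathrm{SL}_3(\mathbb R)$ and $\mathrm{SO}(n,1)$ with $n$ odd. That paper also treats some non-cocompact lattices. The criterion does not apply to $\mathrm{SL}_3(\mathbb Z)$, which is rationally acyclic.

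### New results

**Theorem A.** *An irreducible lattice $\Gamma<G$ is linearly Frobenius stable in each of the following cases.*

* **(a)** *Every simple factor of $G$ has real rank at least 3.*
* **(b)** *$G$ is simple, has property (T), and is not locally isomorphic to $\mathrm{SL}_3(\mathbb R)$, $\mathrm{SL}_3(\mathbb C)$, $\mathrm{SO}(n,2)$ or $\mathrm{Sp}(2,1)$. If $\Gamma$ is not cocompact, we also exclude $G_{2(2)}$ and $\mathrm{Sp}_4(\mathbb C)$.*
* **(c)** *$G$ is linear and not simple, at least one simple factor has property (T), and $\Gamma$ is cocompact.*

Part (a) settles the first conjecture above. Parts (b) and (c) go beyond $(T_2)$. Cocompact lattices in $\mathrm{Sp}(n,1)$, $\mathrm{SU}(n,2)$ and $\mathrm{SL}_3(\mathbb R)^2$ do not have $(T_2)$, and those in (c) need not even have (T). In particular, every cocompact irreducible lattice in a linear Kazhdan group $G$ of *total* rank at least 3 is Frobenius stable. The cases of the second conjecture outside Theorem A are not settled here.

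Parts (a) and (b) follow from a strengthening of the criterion of [DGLT]. For an orthogonal representation on a real Hilbert space $V$, the cup product and the inner product define the square $c^2\in H^4(\Gamma,\mathbb R)$ of a class $c\in H^2(\Gamma,V)$.

**Theorem B.** *Let $\Gamma$ be finitely presented. Suppose that*

$$c^2\neq0\quad\text{for every orthogonal representation }V\text{ and every }0\ne c\in H^2(\Gamma,V).\tag{Sq}$$

*Then $\Gamma$ is linearly Frobenius stable.*

For the operator norm we obtain a complete answer in higher rank.

**Theorem C.** *If $G$ has real rank at least 2, or has property (T), then no irreducible lattice in $G$ is operator stable. In particular, $\mathrm{SL}_n(\mathbb Z)$ is not operator stable for any $n\ge3$.*

We use several existing ideas. The obstruction class and the iteration in Section 3 come from [DGLT]. The passage from almost representations to almost flat bundles goes back to [CGM]. Characteristic classes and cup products were used to obstruct stability in [Da, Gl]; here they are used to prove it. The growth estimate in Section 5 is Borel's [Bo], and Section 7 adapts Voiculescu's homotopy argument [Vo].

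## 2. The bundle of an almost representation

In Sections 2–6, constants never depend on $d$, and matrix error terms are measured in the Frobenius norm.

Fix a word for each element of $\Gamma$, taking the empty word for $e$. If $\rho$ has defect $\varepsilon$, evaluating it on these words gives $\varphi:\Gamma\to U(d)$. It satisfies $\varphi(s)=\rho(s)+O(\varepsilon)$ for $s\in S$, and $\varphi(\gamma)\varphi(\delta)=\varphi(\gamma\delta)+O_{\gamma,\delta}(\varepsilon)$. Put

$$u_\gamma=\varphi(\gamma^{-1}),\qquad t(\gamma,\delta)=u_\gamma^*\,\varphi(\gamma^{-1}\delta)\,u_\delta-1.$$

Then $t=O(\varepsilon)$ and $t^*=-t+O(\varepsilon^2)$.

Let $\Gamma$ act properly and cocompactly on a manifold $N$. Choose a real $f\in C_c^\infty(N)$ whose translates $f_\gamma(x)=f(\gamma^{-1}x)$ satisfy $\sum f_\gamma^2=1$. Put $h_\gamma=f_\gamma^2$.

**Lemma 1.** *Let $D\subset N$ be compact. For small $\varepsilon$ there are a $\Gamma$-equivariant Hermitian bundle $E\to N$ of rank $d$, an invariant unitary connection, and a unitary frame $w$ near $D$, with the following properties. The connection form is $O(\varepsilon)$ in $C^2(D)$. The curvature on $D$ is*

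$$F=\sum_{\gamma,\delta}t(\gamma,\delta)\,dh_\gamma\wedge dh_\delta+O(\varepsilon^2).\tag{1}$$

*Moreover, $s\cdot w(x)=w(sx)\varphi(s)+O(\varepsilon)$ whenever $s\in S$ and $x,sx\in D$.*

*Proof.* Enlarge $D$ so that it meets every orbit. Let $\Gamma$ act on $\ell^2(\Gamma;\mathbb C^d)$ by left translation. For $k\in\Gamma$ define isometries

$$v_k(x)=\big(f_\gamma(x)\varphi(\gamma^{-1}k)\big)_\gamma:\ \mathbb C^d\to\ell^2(\Gamma;\mathbb C^d),$$

and put $v=v_e$. Then $g\cdot v_k(x)=v_{gk}(gx)$ and $v^*dv=0$. On $D$ we have $v_k=v\varphi(k)+O(\varepsilon)$. All estimates in this proof also hold for derivatives, since the derivatives of $v_k$ are bounded in operator norm.

The self-adjoint field $p=\sum_kh_kv_kv_k^*$ is equivariant and equals $vv^*+O(\varepsilon)$ on $D$. Let $q$ be its spectral projection for the spectrum near 1. Let $E$ be the range of $q$, with the connection $q\circ d$. Expanding the Riesz integral for $q$ gives

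$$w:=qv(v^*qv)^{-1/2}=v+y+O(\varepsilon^2),\qquad y=(1-vv^*)pv=O(\varepsilon).$$

This proves the last assertion. Since $v^*y=0$ and $v^*dv=0$,

$$w^*dw=v^*p\,dv-(v^*p\,dv)^*+O(\varepsilon^2).$$

Using $\sum dh_\gamma=0$, we compute

$$v^*v_k=\sum_\gamma h_\gamma(1+t(\gamma,k))u_k^*,\qquad v_k^*dv=\tfrac12u_k\sum_\gamma t(\gamma,k)^*dh_\gamma .$$

Hence $w^*dw=-\sum t(\gamma,k)h_k\,dh_\gamma+O(\varepsilon^2)$, which gives the other assertions. ∎

For a homogeneous cochain $c:\Gamma^{j+1}\to V$, its Whitney form is

$$W(c)=\sum c(\gamma_0,\dots,\gamma_j)\,h_{\gamma_0}\,dh_{\gamma_1}\wedge\dots\wedge dh_{\gamma_j}.$$

One has $W\partial=dW$. If the action is free, then on equivariant cochains $W$ induces the natural map from $H^*(\Gamma,V)$ to the de Rham cohomology of $\Gamma\backslash N$ with coefficients in the flat bundle $V$. That map respects products.

## 3. Proof of Theorem B

It suffices to find $C,\varepsilon_0$ such that every $\rho$ of defect $\varepsilon\le\varepsilon_0$ is within $C\varepsilon$ of some $\rho'$ of defect at most $\varepsilon/2$. Iterating then gives a representation within $2C\varepsilon$.

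If there are no such constants, choose $\rho_n:F_S\to U(d_n)$ of defect $0<\varepsilon_n\le1/n$ with no such $\rho'$ within $n\varepsilon_n$. Limits below are taken along a free ultrafilter.

**The obstruction class.** Let $V$ be the ultraproduct of the Euclidean spaces $\mathfrak u(d_n)$. The formula $\pi(\gamma)=(\operatorname{Ad}\varphi_n(\gamma))_n$ defines an orthogonal representation on $V$. Let $\tau(\gamma,\delta)\in V$ be represented by the skew-Hermitian parts of $t_n(\gamma,\delta)/\varepsilon_n$. The definition of $t$ gives

$$1+t(k^{-1}\gamma,k^{-1}\delta)=u_k\,(1+t(\gamma,k))^*(1+t(\gamma,\delta))(1+t(\delta,k))\,u_k^*.$$

Therefore

$$c(\gamma,\delta,k):=\pi(k)\tau(k^{-1}\gamma,k^{-1}\delta)=\tau(\delta,k)-\tau(\gamma,k)+\tau(\gamma,\delta).$$

The first expression shows that $c$ is equivariant. The second shows that it is a cocycle.

**Its square vanishes.** Let $N_0\to B\Gamma$ be a map from a closed oriented 4-manifold, and apply Lemma 1 to the induced $\Gamma$-cover $N$. The resulting bundles $E_n$ descend to $N_0$. Since $W(c)=dW(\tau)=\sum\tau(\gamma,\delta)\,dh_\gamma\wedge dh_\delta$, formula (1) gives

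$$\int_{N_0}\operatorname{tr}(F_n\wedge F_n)=-\varepsilon_n^2\big(\langle c^2,[N_0]\rangle+o(1)\big).$$

By Chern–Weil theory, the left side is $4\pi^2\langle 2c_2(E_n)-c_1(E_n)^2,[N_0]\rangle\in4\pi^2\mathbb Z$. It tends to zero, so it is zero for almost all $n$. Hence $\langle c^2,[N_0]\rangle=0$. By Thom's theorem, the classes $[N_0]$ span $H_4(\Gamma,\mathbb R)$. So $c^2=0$.

**The correction.** By (Sq), $c=\partial\beta$ for an equivariant cochain $\beta$. Thus

$$\tau(\gamma,\delta)=c(\gamma,\delta,e)=\beta(\delta,e)-\beta(\gamma,e)+\beta(\gamma,\delta).$$

Represent $\beta(\gamma,e)$ by a bounded sequence $\beta_n(\gamma)\in\mathfrak u(d_n)$, and put

$$\varphi_n'(\gamma^{-1})=\varphi_n(\gamma^{-1})\exp(-\varepsilon_n\beta_n(\gamma)).$$

Define $t_n'$ from $\varphi_n'$ as before. Then $t_n'(\gamma,\delta)/\varepsilon_n$ represents

$$\beta(\gamma,e)+\tau(\gamma,\delta)-\pi(\delta)\beta(\delta^{-1}\gamma,e)-\beta(\delta,e)=0.$$

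So $\varphi_n'$ is multiplicative up to $o(\varepsilon_n)$ on each pair of elements. Its restriction to $S$ has defect $o(\varepsilon_n)$ and is within $O(\varepsilon_n)$ of $\rho_n$. This is a contradiction. ∎

## 4. A spectral gap for almost flat bundles

Write $\operatorname{Ad}G=G_1\times G_2$, where $G_1$ is simple with property (T) and $G_2$ may be trivial. Correspondingly, $X=X_1\times X_2$. Let $\Gamma_0<\operatorname{Ad}G$ be a torsion-free lattice, and put $M=\Gamma_0\backslash X$ and $\Omega=\Gamma_0\backslash\operatorname{Ad}G$.

Let $\mathcal E\to M$ be a Hilbert bundle with a metric connection. We also pull it back to $\Omega$, and write $D_Y$ for the covariant derivative along the left-invariant field $Y\in\mathfrak g$. For a compactly supported section $a$ of $T^*X_i\otimes\mathcal E$, put

$$Q_i(a)=\|\nabla_ia\|^2+\langle\operatorname{Ric}_ia,a\rangle .$$

Here the norms are $L^2$-norms, and the subscript $i$ means "along $X_i$". If the curvature of $\mathcal E$ along $X_i$ has operator norm at most $\delta$, the Weitzenböck formula along $X_i$ gives

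$$Q_i(a)=\|d_ia\|^2+\|d_i^*a\|^2+O(\delta)\|a\|^2.\tag{2}$$

**Lemma 2.** *There are $\kappa,\delta_0>0$, independent of $\mathcal E$, such that $Q_1(a)\ge\kappa\|a\|^2$ whenever the curvature of $\mathcal E$ along $X_1$ has operator norm at most $\delta_0$.*

*Proof.* Suppose there are bundles $\mathcal E_n$ with curvature bounds $\delta_n\to0$, and unit vectors $a_n$ with $Q_1(a_n)\le1/n$. We may complexify the bundles. Regard $a_n$ as a $K_1$-equivariant linear map $\mathfrak g_1\to\mathcal H_n=L^2(\Omega,\mathcal E_n)$ vanishing on $\mathfrak k_1$. The vectors $D_Ya_n(Y')$ are bounded. By (2) and equivariance,

$$D_Ya_n(Y')-D_{Y'}a_n(Y)-a_n([Y,Y'])\to0,\qquad\sum_iD_{Y_i}a_n(Y_i)\to0,\tag{3}$$

where $(Y_i)$ is an orthonormal basis of $\mathfrak p_1$.

Let $P_n(Y)=\exp D_Y$ be the unitary operator given by parallel transport along the flow of $Y$. Holonomy around a disc in a $G_1$-orbit differs from 1 by $O(\delta_n\cdot\text{area})$. Hence $\exp Y\mapsto(P_n(Y))_n$ extends to a unitary representation $\pi$ of the universal cover $\widetilde G_1$ on the ultraproduct of the $\mathcal H_n$. It need not be continuous.

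Let $\mathcal H$ be the closed subspace of vectors $(\eta_n)$ satisfying

$$\lim_{r\to0}\ \lim_n\ \sup_{|Y|\le r}\|P_n(Y)\eta_n-\eta_n\|=0.$$

It is invariant, because $P_n(-Y')P_n(Y)P_n(Y')=P_n(e^{-\operatorname{ad}Y'}Y)+O(\delta_n)$ in operator norm, uniformly for $|Y|\le1$. The representation on $\mathcal H$ is continuous.

Suppose that $\xi=(\xi_n)$ and that all the sequences $D_Y\xi_n$ are bounded. Then $\xi\in\mathcal H$. Pairing the identity

$$P_n(sY)\xi_n-\xi_n=\int_0^sP_n(rY)D_Y\xi_n\,dr$$

with vectors of $\mathcal H$ shows that $d\pi(Y)\xi$ exists and is the projection of $(D_Y\xi_n)$ to $\mathcal H$.

By (3), $a=(a_n)$ is therefore a Lie algebra cocycle with values in the $C^1$-vectors of $\mathcal H$, and $\sum d\pi(Y_i)a(Y_i)=0$. The closed form $Y_g\mapsto\pi(g)a(Y)$ integrates to a continuous cocycle on $\widetilde G_1$. This group has (T) [BHV, Theorem 3.5.2], so the Delorme–Guichardet theorem gives $\xi$ with $a(Y)=d\pi(Y)\xi$. Then

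$$1=\sum_i\|a(Y_i)\|^2=-\Big\langle\xi,\sum_id\pi(Y_i)a(Y_i)\Big\rangle=0,$$

a contradiction. ∎

## 5. Proof of Theorem A(a) and A(b)

We verify (Sq). It passes from a finite-index subgroup to $\Gamma$, since restriction is injective. It passes from $\Gamma/Z$ to $\Gamma$ when $Z$ is finite and normal, since $H^*(\Gamma,V)=H^*(\Gamma/Z,V^Z)$. We may therefore assume that $G$ is adjoint and $\Gamma$ is torsion-free. Put $M=\Gamma\backslash X$.

Every cocycle takes values in a separable subrepresentation, so we may take $V$ separable. All the lattices in question are arithmetic, by the theorems of Margulis, Corlette and Gromov–Schoen.

### Part (a)

By [BS1, Theorems B and C], $\Gamma$ has $(T_2)$, and $H^j(\Gamma,\mathbb R)$ is the space of invariant $j$-forms on $X$ for $j<\operatorname{rank}G$. So every $c\in H^2(\Gamma,V)$ has the form $\sum\omega_i\otimes v_i$, where $v_i\in V^\Gamma$ and the $\omega_i$ are the Kähler forms of the Hermitian factors. Then

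$$c^2=\sum_{i,j}\langle v_i,v_j\rangle\,[\omega_i\wedge\omega_j].$$

If $c\neq0$, this invariant form is nonzero, because each $\omega_i^2\ne0$. When $G$ is not simple its rank is at least 6, so $c^2\neq0$.

When $G$ is simple and Hermitian, we must show that $[\omega]^2\ne0$ on $M$. This is clear if $M$ is compact. Otherwise, consider the projective Baily–Borel compactification [BB]. Proper boundary components of an irreducible bounded symmetric domain of rank $r$ have complex dimension at most $\dim_{\mathbb C}X-r$. So the boundary has codimension at least 3, and a generic two-dimensional linear section misses it. This section is a compact complex surface in $M$, on which $\omega^2$ has positive integral. ∎

### Part (b)

By (a) and the classification of simple groups of rank at most 2, it remains to treat $\mathrm{Sp}(n,1)$ and $\mathrm{SU}(n,2)$ for $n\ge3$, and

$$F_{4(-20)},\ \mathrm{Sp}(n,2)\ (n\ge2),\ \mathrm{SO}^*(10),\ E_{6(-14)},\ \mathrm{SL}_3(\mathbb H),\ E_{6(-26)},\ G_2(\mathbb C),\ G_{2(2)},\ \mathrm{Sp}_4(\mathbb C).\tag{4}$$

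**Lemma 3.** *For each of these groups there are a $K$-invariant subspace $P\subset\Lambda^2\mathfrak p^*$ and an invariant form $\psi$ of degree $\dim X-4$ such that:*

1. *every $L^2$-harmonic $V$-valued 2-form on $M$ takes values in $P\otimes V$;*
2. *the quadratic form $\alpha\mapsto(\alpha\wedge\alpha\wedge\psi)/\mathrm{vol}$ is definite on $P$.*

*Proof.* Such a harmonic form is a $K$-map $\Lambda^2\mathfrak p\to\operatorname{Ind}_\Gamma^GV_{\mathbb C}$ killed by the Casimir operator. Decompose the induced representation as a direct integral of irreducibles $\pi$. Almost every component of the form then belongs to $H^2(\mathfrak g,K;\pi)$ [BW, Chapter II]. So it suffices to find the $K$-types that $\Lambda^2\mathfrak p_{\mathbb C}$ shares with irreducible unitary representations having nonzero $H^2$. The trivial representation contributes the invariant 2-forms.

By Vogan–Zuckerman [VZ], any other such representation is an $A_{\mathfrak q}$, where $\mathfrak q=\mathfrak l\oplus\mathfrak u$ is defined by an element of $i\mathfrak k$. Its cohomology vanishes below degree $r=\dim(\mathfrak u\cap\mathfrak p_{\mathbb C})>0$. The only $K$-type it shares with $\Lambda^*\mathfrak p_{\mathbb C}$ is the one generated by $\Lambda^r(\mathfrak u\cap\mathfrak p_{\mathbb C})$.

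*The groups in (4).* Here always $r\ge3$ [VZ, §8]. Take $P=\mathbb R\omega$ and $\psi=*\omega^2$ in the Hermitian cases, and $P=0$ otherwise.

*The group $\mathrm{SU}(n,2)$.* The weights of $\mathfrak p_{\mathbb C}$ are $\pm(e_i-f_j)$. If $\mathfrak q$ is defined by $(x_1,\dots,x_n;y_1,y_2)$, then $r$ is the number of pairs with $x_i\ne y_j$. If $y_1\ne y_2$, then $r\ge n\ge3$. So $0<r\le2$ forces $y_1=y_2$, with exactly one $x_i$ different from this value. The $K$-type then has Hodge type $(2,0)$ or $(0,2)$.

Let $P$ consist of the real forms in $\mathbb C\omega\oplus\Lambda^{2,0}\oplus\Lambda^{0,2}$, and let $\psi=*\omega^2$. The quadratic form is positive definite by the Hodge–Riemann relations.

*The group $\mathrm{Sp}(n,1)$.* The weights of $\mathfrak p_{\mathbb C}=\mathbb C^{2n}\otimes\mathbb C^2$ are $\pm e_i\pm f$. Let $\mathfrak q$ be defined by $x_1\ge\dots\ge x_n\ge0$ and $y\ge0$. If $y>0$, then $r\ge n\ge3$. So $0<r\le2$ forces $y=x_2=0<x_1$, and the $K$-type is $S^2\mathbb C^{2n}$.

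Let $P$ be the corresponding space of real forms, namely the $\mathrm{Sp}(1)$-invariant 2-forms. They are primitive of type $(1,1)$ for each of the three complex structures $I_1,I_2,I_3$. Put $\psi=*(\omega_{I_1}^2+\omega_{I_2}^2+\omega_{I_3}^2)$, which is invariant. Each summand gives a negative definite form on $P$, again by Hodge–Riemann. ∎

Let $\overline M$ be the Borel–Serre compactification [BoS]. It is a compact manifold with corners whose interior is $M$.

**Lemma 4.** *In the cases under consideration, smooth $V$-valued 2-forms on $\overline M$ are square-integrable on $M$. Smooth real 3-forms and 4-forms on $\overline M$ are integrable on $M$.*

*Proof.* We may assume $M$ is noncompact, so the last two groups in (4) are excluded. For $Z$ in a closed positive Weyl chamber, let $2\varrho(Z)$ be the sum of the positive eigenvalues of $\operatorname{ad}Z$. Let $\lambda_j(Z)$ be the sum of its $j$ largest eigenvalues. Both sums count multiplicities.

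Near a boundary point, $\overline M$ has coordinates $(y,e^{-\alpha_1(Z)},\dots,e^{-\alpha_k(Z)})$. Here $y$ ranges over a bounded set, $Z$ lies in the positive chamber of the split component of a rational parabolic subgroup, and the $\alpha_i$ are its simple roots. By the formula for the metric in [Bo, §4], the volume element is comparable to $e^{-2\varrho(Z)}dZ\,dy$, and a smooth $j$-form with $j\le4$ has pointwise norm $O(e^{\lambda_j(Z)})$.

Since $\lambda_3,\lambda_4\le2\lambda_2$, it suffices to prove $\lambda_2(Z)<\varrho(Z)$ for $Z\ne0$. By convexity, we need only check the edges of the chamber. In the usual coordinates for the restricted roots, the values are as follows.

| $G$ | $\varrho$ | upper bound for $\lambda_2$ |
|---|---|---|
| $\mathrm{Sp}(n,1)$; $F_{4(-20)}$ | $2n+1$; $11$ | $4$ |
| $\mathrm{SU}(n,2)$ | $(n+1,n-1)$ | $3$ at $(1,0)$, $4$ at $(1,1)$ |
| $\mathrm{Sp}(n,2)$; $\mathrm{SO}^*(10)$; $E_{6(-14)}$ | $(2n+3,2n-1)$; $(7,3)$; $(11,5)$ | $4$ at $(1,0)$ and at $(1,1)$ |
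| $\mathrm{SL}_3(\mathbb H)$; $E_{6(-26)}$ | $4(\alpha_1+\alpha_2)$; $8(\alpha_1+\alpha_2)$ | $2(\alpha_1+\alpha_2)$ |
| $G_2(\mathbb C)$ | $10\alpha_1+6\alpha_2$ | $6\alpha_1+4\alpha_2$ |

The inequality holds in every row. ∎

Now suppose $c\in H^2(\Gamma,V)$ and $c^2=0$. Represent $c$ by a Whitney form $\alpha$ that is smooth on $\overline M$. Then $\langle\alpha\wedge\alpha\rangle=d\eta$ for a smooth 3-form $\eta$ on $\overline M$. On a complete manifold, $\int d\theta=0$ whenever $\theta$ and $d\theta$ are integrable [Ga]. By Lemma 4,

$$\int_M\langle\alpha\wedge\alpha\rangle\wedge\psi=0.$$

Lemma 2, applied to the flat bundle $V$, and completeness show that $d$ has closed range on $L^2$ one-forms. Thus $\alpha=d\xi+h$ with $\xi,h\in L^2$, $d^*\xi=0$ and $h$ harmonic. Both are smooth by elliptic regularity. Applying [Ga] to $\langle\xi\wedge(\alpha+h)\rangle\wedge\psi$ gives $\int_M\langle h\wedge h\rangle\wedge\psi=0$. By Lemma 3, $h=0$. Hence $c=0$, which proves (Sq). ∎

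## 6. Proof of Theorem A(c)

Choose a torsion-free normal subgroup $\Gamma_0$ of finite index in $\Gamma$, and use the notation of Section 4. Now $M$ is compact and $G_2$ is nontrivial. By irreducibility, each of $G_1$ and $G_2$ acts on $\Omega$ ergodically and with all orbits dense.

Let $E\to M$ be a Hermitian bundle with a unitary connection satisfying $\sup|F|\le C\varepsilon$, where $\varepsilon$ is small. Let $m$ be the component of $F$ in $T^*X_1\otimes T^*X_2\otimes\operatorname{End}E$. Put $\mathcal L=\nabla^*\nabla+\operatorname{Ric}$, where $\operatorname{Ric}$ acts on every covector index.

Let $\Delta$ be the Hodge Laplacian of the connection. In the Weitzenböck formula for $(\Delta F)_{ij}$, the bundle curvature contributes a multiple of $\sum_k[F_{ik},F_{kj}]$. If $i$ and $j$ belong to different factors, each of these commutators contains a component of $m$. For such indices we also have $R_{ijkl}=0$. Since $|AB|\le|A||B|$, it follows that

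$$(\Delta F)_{\rm mixed}=\mathcal Lm+O(\varepsilon|m|).\tag{5}$$

The bundle $T^*X_2$ is flat along $X_1$, and $T^*X_1$ is flat along $X_2$. So Lemma 2 and (2) give

$$\langle\mathcal Lm,m\rangle=Q_1(m)+Q_2(m)\ge(\kappa-C\varepsilon)\|m\|^2.\tag{6}$$

### An energy gap independent of the rank

For a fixed structure group, Yang–Mills energy gaps hold on arbitrary closed manifolds [Fe]. We need a gap that is uniform in $d$.

**Proposition 5.** *There is $\varepsilon_1>0$, depending only on $M$, such that every unitary connection with $d_\nabla^*F=0$ and $\sup|F|\le\varepsilon_1$ is flat.*

*Proof.* Put $\varepsilon=\sup|F|$. Since $\Delta F=0$, (5) and (6) give $m=0$. On sections of $\operatorname{End}E$ over $\Omega$,

$$[D_Y,D_{Y'}]-D_{[Y,Y']}=\operatorname{ad}F(Y,Y'),\tag{7}$$

where $F(\mathfrak k,\cdot)=0$ and $F(\mathfrak g_1,\mathfrak g_2)=0$.

Let $\mathcal B$ be the $*$-algebra of smooth sections of $\operatorname{End}E$ over $\Omega$ killed by $D_Y$ for all $Y\in\mathfrak g_1$. Its elements have constant pointwise norm, since $G_1$-orbits are dense. Evaluation at a point therefore embeds $\mathcal B$ in $M_d(\mathbb C)$. By the Bianchi identity, $F(Y,Y')\in\mathcal B$ for $Y,Y'\in\mathfrak g_2$.

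By (7), each $D_Y$ with $Y\in\mathfrak g_2$ preserves $\mathcal B$. It acts as a $*$-derivation, so it equals $\operatorname{ad}a_Y$ for a unique skew-Hermitian $a_Y\in[\mathcal B,\mathcal B]$. Again by (7), $[a_Y,a_{Y'}]-a_{[Y,Y']}$ is the orthogonal projection of $F(Y,Y')$ to $[\mathcal B,\mathcal B]$. Thus

$$[a_Y,a_{Y'}]-a_{[Y,Y']}=O(\varepsilon),\qquad [a_T,a_Y]=a_{[T,Y]}\quad(T\in\mathfrak k_2).\tag{8}$$

Let $(Y_i)$ be an orthonormal basis of $\mathfrak p_2$ for the Killing form, and write $a_i=a_{Y_i}$. Recall that $\sum_i[Y_i,[Y_i,Y]]=Y/2$ for $Y\in\mathfrak p_2$. By (8),

$$\sum_{i,j}\langle[a_i,a_j],a_{[Y_i,Y_j]}\rangle=\sum_{i,j}\langle a_j,a_{[[Y_i,Y_j],Y_i]}\rangle=-\tfrac12\sum_j|a_j|^2\le0.$$

Consequently,

$$\sum_{i,j}|a_{[Y_i,Y_j]}|^2\le\sum_{i,j}\big|[a_i,a_j]-a_{[Y_i,Y_j]}\big|^2=O(\varepsilon^2).$$

Since $\mathfrak k_2=[\mathfrak p_2,\mathfrak p_2]$, we get $a_T=O(\varepsilon)$ for each fixed $T\in\mathfrak k_2$.

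Fix a basis of $\mathfrak k_2$ consisting of elements with $\exp T=1$. For these, $\exp D_T=1$, because the bundle is pulled back from $M$. The skew-adjoint operator $\operatorname{ad}a_T$ on $\mathcal B$ therefore has eigenvalues in $2\pi i\mathbb Z$. For small $\varepsilon$ this forces $a_T=0$. Since $\mathfrak p_2=[\mathfrak k_2,\mathfrak p_2]$, (8) gives $a_Y=0$ for all $Y\in\mathfrak g_2$.

Thus $F(Y,Y')$ is parallel on $\Omega$ for $Y,Y'\in\mathfrak g_2$. Property (T) was used only to show that $m=0$, so the same argument applies with the factors exchanged. All components of $F$ are therefore parallel. In particular they are constant along $K$-orbits, so $F$ is $K$-invariant at each point. Hence

$$F=\sum_i\omega_i\otimes\theta_i,$$

where the $\omega_i$ are the Kähler forms of the Hermitian simple factors and the $\theta_i$ are parallel skew-Hermitian endomorphisms.

The form $\operatorname{tr}(F\wedge F)=-\sum\langle\theta_i,\theta_j\rangle\,\omega_i\wedge\omega_j$ is parallel, hence harmonic. Its periods on a fixed finite generating set of $H_4(M,\mathbb Z)$ lie in $4\pi^2\mathbb Z$ and are $O(\varepsilon^2)$. For small $\varepsilon$ the form is therefore zero.

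By arithmeticity [Ma], all simple factors of $G$ have the same absolute type. This type is not $A_1$, since $G_1$ has (T). So every $\omega_i^2$ is nonzero, and every $\theta_i$ vanishes. ∎

### The flow

Let $\rho$ have small defect $\varepsilon$. Apply Lemma 1 with $N=X$, taking for $D$ a ball about a point $x_0$ that contains $Sx_0$ and meets every orbit. We obtain a $\Gamma/\Gamma_0$-invariant connection $\nabla^0$ on a bundle $E\to M$. Both $F$ and $b:=d_\nabla^*F$ are $O(\varepsilon)$ pointwise.

Run the Yang–Mills flow $\partial_t\nabla^t=-b$. We use the following standard facts for a fixed bundle on a closed manifold [DK, §6.3; We; Uh]. The flow has a unique smooth solution, which continues as long as $F$ stays bounded. If $F$ is bounded on $[0,\infty)$, then so are its covariant derivatives, and some sequence $\nabla^{t_j}$ with $t_j\to\infty$ converges smoothly modulo gauge transformations. We use no constants from these statements. By uniqueness, the flow preserves $\Gamma/\Gamma_0$-invariance.

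Since $d_\nabla^*b=0$, the evolution equations are

$$\partial_tF=-\Delta F,\qquad(\partial_t+\mathcal L)b=F*b,\qquad\tfrac d{dt}\|F\|^2=-2\|b\|^2,\tag{9}$$

where $(F*b)_j$ is a constant multiple of $\sum_k[F_{jk},b_k]$.

If a function $u\ge0$ satisfies $(\partial_t+\Delta)u\le Cu$, comparison with the scalar heat kernel of $M$ gives

$$\sup u(t)\le C'\sup u(0)\quad(t\le2),\qquad\sup u(t)\le C'\int_{t-2}^{t-1}\!\!\int_Mu\quad(t\ge2).\tag{10}$$

**Step 1: the curvature stays small.** As long as $|F|\le1$, estimate (10) applies to $|F|^2$ and to $|b|^2$. With the energy identity in (9), it gives $|F|,|b|\le C\varepsilon$. For small $\varepsilon$, the flow therefore exists for all time with these bounds, and $\sup|b|\to0$.

Let $\nabla^\infty$ be a limit of gauge transforms of $\nabla^{t_j}$. It is a Yang–Mills connection, so it is flat by Proposition 5. It remains to show that the flow moves only a distance $O(\varepsilon)$.

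**Step 2: the displacement along $X_1$ is small.** Write $b=b^{(1)}+b^{(2)}$ according to the factors. By (5) and (9),

$$(\partial_t+\mathcal L)m=O(\varepsilon|m|),\qquad(\partial_t+\mathcal L)b^{(1)}=O(\varepsilon|b^{(1)}|+\varepsilon|m|).$$

Lemma 2 gives $\langle\mathcal Lb^{(1)},b^{(1)}\rangle\ge\kappa\|b^{(1)}\|^2$. Together with (6), this shows that $u=|m|^2+|b^{(1)}|^2$ satisfies $\int_Mu\le C\varepsilon^2e^{-\kappa t}$. By (10), $\sup|b^{(1)}|\le C\varepsilon e^{-\kappa t/2}$. Hence

$$\sup|\nabla_1^t-\nabla_1^{t'}|\le C\varepsilon\qquad\text{for all }t,t'.\tag{11}$$

**Step 3: the whole displacement is small.** The flat connection $\nabla^\infty$ makes $\mathcal H=L^2(\Omega,\operatorname{End}E)$ a unitary representation of $G_1\times G_2$. By ergodicity, pointwise inner products of $G_1$-invariant sections are constant. So $\mathcal H^{G_1}$ is finite-dimensional. Since $G_2$ has no compact factors, it acts trivially on this space.

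A section $\xi$ of $T^*X_2\otimes\operatorname{End}E$ is a $K_2$-map $\mathfrak p_2\to\mathcal H^{K_1}$. Its image is orthogonal to $\mathcal H^{G_1}$, because $\mathfrak p_2^{K_2}=0$. Property (T) therefore gives $\|\nabla_1^\infty\xi\|\ge\kappa_1\|\xi\|$, with $\kappa_1>0$ depending only on $G_1$.

This inequality is gauge invariant. By the convergence in Step 1 and by (11),

$$\|\nabla_1^t\xi\|\ge(\kappa_1-C\varepsilon)\|\xi\|\qquad\text{for all }t.$$

Now $\langle\mathcal Lb^{(2)},b^{(2)}\rangle=\|\nabla_1b^{(2)}\|^2+Q_2(b^{(2)})$. Using (2) and the bound for $b^{(1)}$, we obtain $\langle\mathcal Lb,b\rangle\ge\kappa_2\|b\|^2$, with $\kappa_2>0$ independent of $d$ and $t$. By (9) and (10), $\sup|b|\le C\varepsilon e^{-\kappa_2t/2}$. Thus

$$\sup|\nabla^t-\nabla^0|\le C\varepsilon\qquad\text{for all }t.\tag{12}$$

**Step 4: holonomy.** Lift to $X$, and identify $E_{x_0}$ with $\mathbb C^d$ using $w(x_0)$. Let $\sigma_j(\gamma)\in U(d)$ be the action of $\gamma$, followed by $\nabla^{t_j}$-parallel transport along the geodesic from $\gamma x_0$ to $x_0$. Lemma 1 and (12) give $\sigma_j(s)=\rho(s)+O(\varepsilon)$ for $s\in S$.

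The matrices $\sigma_j(\gamma)\sigma_j(\delta)$ and $\sigma_j(\gamma\delta)$ differ by the holonomy around a fixed geodesic triangle. This holonomy tends to 1, since $\sup|F(t_j)|\to0$. A subsequential limit of $\sigma_j$ is therefore a representation of $\Gamma$ within $C\varepsilon$ of $\rho$. ∎

## 7. Proof of Theorem C

Operator stability passes to quotients by finite normal subgroups, since a representation of a finite group that is close to the trivial one is trivial. So we may assume that $G$ is adjoint. Cocompact lattices in non-simple groups are covered by [BLSW, Theorem 1.5]. We may thus assume that $\Gamma$ has (T), or is non-cocompact of higher rank.

**Step 1: close representations are equivalent.** We first note that the finite-dimensional unitary representations of $\Gamma$ have a uniform spectral gap. This is clear if $\Gamma$ has (T).

In the other case, these representations have finite image by superrigidity [Ma]. The assertion is then property $(\tau)$, which is a commensurability invariant. To check it, we may replace $\Gamma$ by the integral points of a simply connected group. Congruence representations have a uniform gap [Cl], and the congruence kernel is finite [Se, Ra]. So there is a finite-index normal subgroup $\Gamma'$ such that every irreducible representation with finite image lies in $\sigma\otimes\ell^2(\Gamma/\Gamma')$ for some irreducible congruence representation $\sigma$.

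An almost invariant vector in this tensor product is an operator $T$ of rank at most $[\Gamma:\Gamma']$. Then $TT^*$ is almost invariant in $\sigma\otimes\bar\sigma$, hence close to a scalar. This bounds $\dim\sigma$. Only finitely many $\sigma$ remain, because the gap in $\sigma\otimes\bar\sigma'$ keeps inequivalent ones uniformly apart. This proves the uniform gap.

It follows that there is $\eta_0>0$ such that *any two representations $\sigma,\sigma':\Gamma\to U(d)$ that are $\eta_0$-close on $S$ in operator norm are equivalent.* Indeed, let $\nu$ be irreducible. Every nonzero $T\in\operatorname{Hom}_\Gamma(\nu,\sigma)$ is $\eta_0$-almost invariant in $\operatorname{Hom}(\nu,\sigma')$, so its projection to $\operatorname{Hom}_\Gamma(\nu,\sigma')$ is nonzero. The multiplicity of $\nu$ in $\sigma$ is therefore at most its multiplicity in $\sigma'$. By symmetry they are equal.

**Step 2: a free subgroup.** The Zariski-dense group $\Gamma$ contains a Zariski-dense free Anosov subgroup $\Lambda$ [Be, §4.3; ELO, Lemmas 7.2–7.3]. Let $z_1,\dots,z_l$ be a free basis, which we include in $S$.

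Anosov subgroups are coarse equivariant retracts of $X$ [KL]. Composing a retraction with an orbit map gives $r:\Gamma\to\Lambda$ with $r(\lambda\gamma)=\lambda r(\gamma)$ for $\lambda\in\Lambda$, such that

$$\{r(\gamma)^{-1}r(\gamma g):\gamma\in\Gamma\}\ \text{ is finite for every }g\in\Gamma.\tag{13}$$

By arithmeticity, the adjoint representation of $\Gamma$ can be written over a number field. Restriction of scalars embeds $\Gamma$ in some $\mathrm{GL}_k(\mathbb Z[1/q])$. The Zariski closure of $\Lambda$ there has semisimple identity component, since this holds in each Galois conjugate of the adjoint representation.

Let $\Gamma_p$ be the image of $\Gamma$ modulo a prime $p\nmid q$. By the theorem of Salehi Golsefidy and Varjú [SV], the images of $\Lambda$ form an expander family. Thus, for some $0<\mu<1$ independent of $p$, the operator

$$\Xi=\frac1{2l}\sum_i(z_i+z_i^{-1})$$

has no spectrum in $(1-2\mu,1)$ on $\ell^2(\Gamma_p)$. Define a character $\chi$ of $\Lambda$ by $\chi(z_i)=e^{i\theta}$, where $\cos\theta=1-\mu$.

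**Step 3: a path of representations.** The unitary group of $\ell^2(\Lambda)$ is path connected in norm, and $\Lambda$ is free. So there is a path of representations $\nu_t$ of $\Lambda$, norm continuous on each element, from the regular representation to $\chi\cdot1$. Induce it to $\ell^2(\Lambda\backslash\Gamma;\ell^2\Lambda)$ by the formula

$$(\pi_t(g)\xi)(\Lambda\gamma)=\nu_t\big(r(\gamma)^{-1}r(\gamma g)\big)\,\xi(\Lambda\gamma g).$$

By (13), $t\mapsto\pi_t(g)$ is norm continuous. The representation $\pi_0$ is the regular representation of $\Gamma$, so we identify the space with $\ell^2(\Gamma)$. Any unit vector $\xi$ supported on the trivial coset satisfies $\pi_1(z_i)\xi=e^{i\theta}\xi$.

**Step 4: a path of finite-dimensional almost representations.** Fix $\delta>0$ and a finite symmetric set $\Sigma\subset\Gamma$ containing $S$ and $e$. Choose $n$ such that $\|\pi_t(g)-\pi_{t'}(g)\|_{\rm op}<\delta$ whenever $g\in\Sigma^2$ and $|t-t'|\le1/n$. Choose continuous functions $f_0,\dots,f_n\ge0$ on $[0,1]$ with $\sum f_j^2=1$ and $f_j(x)=0$ for $|x-j/n|\ge1/n$.

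There is a sequence of positive contractions $Q$ on $\ell^2(\Gamma)$ with finitely supported matrices, tending strongly to 1, that asymptotically commute in norm with every $\pi_t(g)$, uniformly in $t$. This is a quasicentral approximate unit [Ar]. For $s\in[0,1]$ put

$$\psi_s(g)=\pi_0(g)+\sum_{j=1}^nf_j(Q)\big(\pi_{sj/n}(g)-\pi_0(g)\big)f_j(Q).$$

Up to an error tending to zero along the sequence, this equals $\sum_{j=0}^nf_j(Q)^2\pi_{sj/n}(g)$. Since $f_if_j=0$ for $|i-j|>1$, we have, again up to such an error,

$$\psi_s(g)\psi_s(h)-\psi_s(gh)=\sum_{|i-j|\le1}(f_if_j)(Q)\,\pi_{si/n}(g)\big(\pi_{sj/n}(h)-\pi_{si/n}(h)\big)\,(f_if_j)(Q).$$

The right side has norm at most $\delta$, because $\sum(f_if_j)^2=1$. Also $\psi_s(g)^*=\psi_s(g^{-1})$ and $\psi_s(e)=1$. For $Q$ far enough along the sequence, all the $\psi_s$ are therefore $2\delta$-multiplicative on $\Sigma$ and $2\delta$-unitary on $\Sigma^2$.

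We have $\psi_0=\pi_0$, and $\psi_1(g)\to\pi_1(g)$ strongly along the sequence. So we can also arrange that $\|\psi_1(z_i)\xi'-e^{i\theta}\xi'\|<\delta$ for a finitely supported unit vector $\xi'$.

All the differences $\psi_s(g)-\pi_0(g)$ have matrices supported in $B\times B$ for one finite set $B\subset\Gamma$, which we take to contain the support of $\xi'$. For large $p$, the set $\Sigma^2B$ injects into $\Gamma_p$. Add these same finite matrices to the regular representation on $\ell^2(\Gamma_p)$. All the estimates above are unchanged, since they involve only entries indexed by $\Sigma^2B$.

Take unitary parts in the polar decomposition, and choose $\Sigma$ large and $\delta$ small. We obtain continuous paths

$$\rho_s:F_S\to U(\ell^2(\Gamma_p)),\qquad s\in[0,1],$$

of arbitrarily small operator defect. Each starts at the regular representation of $\Gamma_p$, and $\|\rho_1(z_i)\xi'-e^{i\theta}\xi'\|$ is as small as we wish.

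**Step 5: conclusion.** Suppose that $\Gamma$ is operator stable, and fix $\eta<\min(\eta_0/3,\mu/2)$. Choose a path as in Step 4 such that every $\rho_s$ is $\eta$-close on $S$ to a representation $\sigma_s$, and $\|\rho_1(z_i)\xi'-e^{i\theta}\xi'\|<\eta$. Take $\sigma_0=\rho_0$.

By Step 1, $\sigma_s$ and $\sigma_{s'}$ are equivalent whenever $s$ and $s'$ are close. Hence $\sigma_1$ is equivalent to $\ell^2(\Gamma_p)$. But

$$\|\sigma_1(\Xi)\xi'-(1-\mu)\xi'\|\le2\eta<\mu .$$

So $\Xi$ has spectrum in $(1-2\mu,1)$ on $\ell^2(\Gamma_p)$, contradicting Step 2. ∎

## References

* [Ar] W. Arveson, *Notes on extensions of C\*-algebras*, Duke Math. J. 44 (1977).
* [BB] W. Baily, A. Borel, *Compactification of arithmetic quotients of bounded symmetric domains*, Ann. of Math. 84 (1966).
* [Be] Y. Benoist, *Propriétés asymptotiques des groupes linéaires*, Geom. Funct. Anal. 7 (1997).
* [BHV] B. Bekka, P. de la Harpe, A. Valette, *Kazhdan's Property (T)*, Cambridge, 2008.
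* [BLSW] U. Bader, A. Lubotzky, R. Sauer, S. Weinberger, *Stability and instability of lattices in semisimple groups*, arXiv:2303.08943.
* [Bo] A. Borel, *Stable real cohomology of arithmetic groups*, Ann. Sci. ENS 7 (1974).
* [BoS] A. Borel, J.-P. Serre, *Corners and arithmetic groups*, Comment. Math. Helv. 48 (1973).
* [BS1] U. Bader, R. Sauer, *Higher Kazhdan property and unitary cohomology of arithmetic groups*, arXiv:2308.06517.
* [BS2] U. Bader, R. Sauer, *Higher property T and below-rank phenomena of lattices*, arXiv:2511.20192.
* [BW] A. Borel, N. Wallach, *Continuous Cohomology, Discrete Subgroups, and Representations of Reductive Groups*, 2nd ed., AMS, 2000.
* [CGM] A. Connes, M. Gromov, H. Moscovici, *Conjecture de Novikov et fibrés presque plats*, C. R. Acad. Sci. Paris 310 (1990).
* [Cl] L. Clozel, *Démonstration de la conjecture τ*, Invent. Math. 151 (2003).
* [Da] M. Dadarlat, *Obstructions to matricial stability of discrete groups and almost flat K-theory*, Adv. Math. 384 (2021).
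* [DGLT] M. De Chiffre, L. Glebsky, A. Lubotzky, A. Thom, *Stability, cohomology vanishing, and nonapproximable groups*, Forum Math. Sigma 8 (2020).
* [DK] S. Donaldson, P. Kronheimer, *The Geometry of Four-Manifolds*, Oxford, 1990.
* [ELO] S. Edwards, M. Lee, H. Oh, *Anosov groups: local mixing, counting, and equidistribution*, arXiv:2003.14277.
* [Fe] P. Feehan, *Energy gap for Yang–Mills connections, II*, Adv. Math. 312 (2017).
* [Ga] M. Gaffney, *A special Stokes's theorem for complete Riemannian manifolds*, Ann. of Math. 60 (1954).
* [Gl] F. Glebe, *A cup product obstruction to Frobenius stability*, arXiv:2312.01533.
* [KL] M. Kapovich, B. Leeb, *Finsler bordifications of symmetric and certain locally symmetric spaces*, Geom. Topol. 22 (2018).
* [Ma] G. Margulis, *Discrete Subgroups of Semisimple Lie Groups*, Springer, 1991.
* [Ra] M. S. Raghunathan, *On the congruence subgroup problem*, I: Publ. Math. IHÉS 46 (1976); II: Invent. Math. 85 (1986).
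* [Se] J.-P. Serre, *Le problème des groupes de congruence pour SL₂*, Ann. of Math. 92 (1970).
* [SV] A. Salehi Golsefidy, P. Varjú, *Expansion in perfect groups*, Geom. Funct. Anal. 22 (2012).
* [Uh] K. Uhlenbeck, *Connections with $L^p$ bounds on curvature*, Comm. Math. Phys. 83 (1982).
* [Vo] D. Voiculescu, *A note on quasi-diagonal C\*-algebras and homotopy*, Duke Math. J. 62 (1991).
* [VZ] D. Vogan, G. Zuckerman, *Unitary representations with non-zero cohomology*, Compositio Math. 53 (1984).
* [We] B. Weinkove, *Singularity formation in the Yang–Mills flow*, Calc. Var. Partial Differential Equations 19 (2004).
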